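\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}

\title[The nonlinear kinetic Fokker--Planck equation]{Global classical solutions and a particle approximation for the nonlinear kinetic Fokker--Planck equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 82C40, 35Q84. Secondary: 60K35, 82C22.}
\keywords{Fokker--Planck equation, Landau equation, large data, kinetic limits.}

\begin{document}

\begin{abstract}
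We study the kinetic Fokker--Planck equation on a torus in which friction and diffusion are driven by the local mean velocity and temperature of the solution. For bounded collision frequencies we prove global existence and uniqueness of classical solutions of arbitrary size. This holds for data with power-law tails, and also for data with Gaussian tails if the frequency vanishes at vacuum. The proof applies to the inhomogeneous Landau equation with Maxwell molecules, and shows that its solutions continue as long as the supremum of the density is integrable in time. For unit frequency, we use the coupling devised by Butt\`a and Pulvirenti for the BGK model to derive the Fokker--Planck equation from an $N$-particle system, for all times and with an interaction range that shrinks like a power of $N$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:1}

The subject of this paper is the kinetic equation
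\begin{equation}
\label{FP}
\partial_t f+v\cdot\nabla_x f=\lambda(\varrho)\,\nabla_v\cdot\big(T\nabla_v f+(v-u)f\big)
\end{equation}
for a distribution function $f=f(x,v,t)$ on $\bb T^d\times\bb R^d$, where
\[
\varrho=\int\!\rmd v\,f\,,\qquad \varrho u=\int\!\rmd v\,f\,v\,,\qquad \varrho(|u|^2+dT)=\int\!\rmd v\,f\,|v|^2\,,
\]
and $\lambda>0$ is the collision frequency.

Eq.~\eqref{FP} is the diffusive relative of the BGK equation: a particle approaches the local Maxwellian by an Ornstein--Uhlenbeck motion instead of a single jump. The model conserves mass, momentum and energy, and has an $H$-theorem. It is known in plasma physics as the Dougherty equation \cite{D}, see also \cite{V}, and it underlies the Fokker--Planck particle methods for rarefied gases \cite{JTH}. For $\lambda=1$ it is the forward equation of the process
\begin{equation}
\label{MKV}
\rmd x=v\,\rmd t\,,\qquad \rmd v=\big(\bb E[v\,|\,x]-v\big)\rmd t+\sqrt{\tfrac 2d\tr\mathrm{Cov}(v\,|\,x)}\;\rmd W\,.
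\end{equation}

For the BGK equation with $\lambda=1$, Perthame and Pulvirenti \cite{PP} proved in 1993 that large data have a unique global solution with bounded hydrodynamical fields. On this basis the equation was derived from a particle system in \cite{BHP,BP}. To our knowledge, both questions have remained open for Eq.~\eqref{FP}. For large data, the known global solutions are weak ones \cite{CHY}, without uniqueness or pointwise bounds on $u$ and $T$. Global classical solutions have been constructed near a Maxwellian \cite{LY}, and for models in which $u$ and $T$ are replaced by constants \cite{IM,AZ}. The theory of conditional processes covers a conditional drift \cite{BJT,A}, but not kinetic models in which the noise is conditional as well, a gap pointed out in \cite{BJ}.

A related question concerns the inhomogeneous Landau equation with Maxwell molecules, which is locally well posed \cite{ST}. The conditional regularity theory for the Landau equation assumes bounds on both the density and the energy \cite{GIMV,HS,HST1}. In the Coulomb case a bound on $f$ itself suffices \cite{GH}. We know of no criterion that involves the density alone.

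The difficulty in Eq.~\eqref{FP} is that $u$ and $T$ are quotients by $\varrho$. In the BGK model a fraction $\rme^{-t}$ of the particles has not yet jumped, and this keeps $\varrho$ away from zero. Here every particle feels the fields at every instant. Large fields could empty a region, and this could produce still larger fields.

Let us explain informally why this loop does not end in a blow-up. Let $\Theta(t)$ be the time integral of $\sup_x\lambda(\varrho)(|u|^2+dT)$. By time $t$ the fields have displaced a velocity by about $\sqrt\Theta$, with a Gaussian tail. If a distribution of mass $\varrho$ lies below $\exp(-|v|^2/\Theta)$, its mean square velocity is at most of order $\Theta(\log\Theta+\log_+\varrho^{-1})$. Thus an approach to vacuum costs only a logarithm. This is harmless if $\lambda$ vanishes at vacuum. It is also harmless if the datum has a power-law tail, since then $\varrho$ cannot fall below a negative power of $\Theta$. In both cases
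\[
\dot\Theta\le C\big(1+\|\lambda(\varrho)\|_\infty\big)\,\Theta\log\Theta\,,
\]
and $\Theta$ stays finite as long as $\|\lambda(\varrho)\|_\infty$ is integrable in time.

We turn this argument into a proof of global well-posedness for bounded $\lambda$, and of a continuation criterion in terms of the density alone for $\lambda(\varrho)=\varrho$, which includes the Landau equation (Theorem \ref{teo:wp}). For $\lambda=1$ we then construct the process \eqref{MKV} and obtain it as the limit of a particle system (Theorem \ref{teo:main}). Two cases are not settled: global regularity for $\lambda(\varrho)=\varrho$, and for $\lambda=1$ with Gaussian tails.

Our starting point is the idea of Butt\`a and Pulvirenti \cite{BP}. The local fields are averages with normalized weights, and if a particle reads them at a randomly displaced point, they are controlled even when vacuum occurs. The particle system can then be coupled to independent copies, at a cost given by the Wasserstein distance between two Maxwellians, which is estimated separately on a good and a bad set. We take from \cite{BP} the smeared fields, the bound on the weights, and this scheme of proof. We add the a priori estimate described above, and a duality argument in the spirit of \cite{FLO}, which replaces the logarithmic range of \cite{BP} by a power of $N$. The passage from bounded fields to regularity and uniqueness follows the work on the Landau equation: the change of variables comes from \cite{CSS}, the stochastic representation from \cite{HST1}, and the use of a time-integrable bound on $\nabla_v^2f$ from \cite{HST2}.

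The results are stated in Section \ref{sec:2}. Section \ref{sec:3} introduces the stochastic characteristics and the coupling. The lemmas are collected in Section \ref{sec:4}. In Section \ref{sec:5} we solve the kinetic equations and compare the particle system with a regularized equation. The regularization is removed in Section \ref{sec:6}.

\section{Notation and results}
\label{sec:2}

We fix $d\ge2$ and use the following notation.
\begin{itemize}
\item $\bb T^d$ is the torus of side one, $\jb v=(1+|v|^2)^{1/2}$, and $\mc N_k(h)=\sup_{x,v}\jb v^k|h(x,v)|$.
\item $\varphi(x)=\eps^{-d}\bar\varphi(x/\eps)$, $\eps\in(0,1]$, where $\bar\varphi$ is a smooth even probability density supported in $\{|x|<1/2\}$. For $\eps=0$, $\varphi$ is the Dirac mass.
\item $\mc W_2$ is the 2-Wasserstein distance, and $M_{u,T}$ is the Maxwellian of mean $u$ and temperature $T$.
\item $m_h(x)=\int\!\rmd v\,h(x,v)\,(1,v)\otimes(1,v)$ is the matrix of moments of $h$. Note that $|m_h|\le C\mc N_k(h)$ if $k>d+2$.
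\end{itemize}
A positive definite symmetric matrix of size $d+1$ can be written as
\[
m=\varrho\begin{pmatrix}1&u^{\mathsf T}\\ u&\Sigma+u\otimes u\end{pmatrix},\qquad \varrho>0\,,\quad\Sigma>0\,.
\]
This defines $\varrho$, $u$, $\Sigma$, $T=\frac1d\tr\Sigma$, and $e=|u|^2+dT$ as smooth functions of $m$. They are Lipschitz on each compact convex set $\mc K_\kappa=\{m\colon\kappa I\le m\le\kappa^{-1}I\}$.

\subsection{The kinetic equations}
\label{sec:2.1}

Let $\lambda$ be smooth and positive on $(0,\infty)$. We consider
\begin{equation}
\label{kin}
\partial_tf+v\cdot\nabla_xf=Q_{m_f}f\,,\qquad f(0)=f_0\,,
\end{equation}
where $Q_mh=A(m,v):\nabla_v^2h+b(m,v)\cdot\nabla_vh+c(m)h$ is one of the operators
\begin{align}
\label{QFP}
Q_mh&=\lambda(\varrho)\big[T\Delta_vh+(v-u)\cdot\nabla_vh+d\,h\big]\,,\\
\label{QL}
Q_mh&=\lambda(\varrho)\big[\Pi\big((v-u)\otimes(v-u)+\Sigma\big):\nabla_v^2h+d(d-1)h\big]\,,
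\end{align}
with $\Pi(M)=(\tr M)I-M$. The first gives Eq.~\eqref{FP}. The second, with $\lambda(\varrho)=\varrho$, gives the Landau equation with Maxwell molecules.

A \emph{classical solution} of a kinetic equation on $[0,\bar t]$ is a continuous function $f$ whose distributional derivatives $\nabla_vf$, $\nabla_v^2f$, and $(\partial_t+v\cdot\nabla_x)f$ are continuous for $t>0$ and satisfy the equation. For the nonlinear equations we also require $f\ge0$, $\varrho_f>0$, and $\sup_{t\le\bar t}\mc N_k(f(t))<\infty$ for some $k>d+2$. Then $m_f$ is continuous and positive definite.

The datum $f_0$ is a strictly positive Lipschitz probability density with
\begin{equation}
\label{f0}
\mc N_q(f_0)+\mc N_q(|\nabla_{x,v}f_0|)<\infty\quad\text{for some }q>d+4\,.
\end{equation}
We assume one of the following conditions, for some $c_0>0$:
\begin{itemize}
\item[(P)] $f_0(x,v)\ge c_0\jb v^{-q}$;
\item[(G)] $f_0(x,v)\le c_0^{-1}\rme^{-c_0|v|^2}$, and $\sup_{0<r<1}\lambda(r)\log(1/r)<\infty$.
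\end{itemize}

\begin{theorem}
\label{teo:wp}
Let $Q$ be given by Eq.~\eqref{QFP} or Eq.~\eqref{QL}. Assume Eq.~\eqref{f0} and either {\rm (P)} or {\rm (G)}. Then Eq.~\eqref{kin} has a unique maximal classical solution, defined on an interval $[0,t^*)$ with $t^*>0$, and
\begin{equation}
\label{crit}
t^*<\infty\quad\Longrightarrow\quad\int_0^{t^*}\!\rmd t\,\|\lambda(\varrho_f(t))\|_\infty=\infty\,.
\end{equation}
In particular, the solution is global if $\lambda$ is bounded. On compact subintervals of $[0,t^*)$, the fields $\varrho_f,u_f,T_f$ are bounded and Lipschitz in $x$, and $\varrho_f,T_f$ are bounded away from zero.
\end{theorem}

No smallness is assumed. Condition (P) defines an open and dense subset of the probability densities satisfying Eq.~\eqref{f0}, in the norm written there, since it holds after adding any positive multiple of $\jb v^{-q}$. Condition (G) allows every local Maxwellian with Lipschitz parameters and positive density and temperature, and frequencies such as $\varrho^a$ or $\varrho/(1+a\varrho)$ with $a>0$.

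\subsection{The stochastic particle system}
\label{sec:2.2}

Given $N$ particles $z_i=(x_i,v_i)$ and $\eps>0$, let $\mu_N$ be their empirical measure and $m_N^\varphi=\varphi*m_{\mu_N}$. The corresponding fields are $\varrho_N^\varphi(\xi)=\frac1N\sum_j\varphi(\xi-x_j)$ and
\[
u_N^\varphi(\xi)=\sum_jp_j(\xi)v_j\,,\qquad T_N^\varphi(\xi)=\frac1d\sum_jp_j(\xi)|v_j-u_N^\varphi(\xi)|^2\,,
\]
where $p_j(\xi)=\varphi(\xi-x_j)/(N\varrho_N^\varphi(\xi))$, and $p_j(\xi)=0$ if $\varrho_N^\varphi(\xi)=0$. We set $U_N=\varphi*u_N^\varphi$ and $D_N=\varphi*T_N^\varphi$. This second convolution averages over the random displacement used in \cite{BP}. The dynamics is
\begin{equation}
\label{part}
\rmd x_i=v_i\,\rmd t\,,\qquad \rmd v_i=\big(U_N(x_i)-v_i\big)\rmd t+\sqrt{2D_N(x_i)}\,\rmd W_i\,,
\end{equation}
where the $W_i$ are independent Brownian motions and the $z_i(0)$ are independent with density $f_0$.

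Since $\varrho_N^\varphi(\xi)>0$ wherever $\varphi(\xi-x_i)>0$, the coefficients are continuous in the configuration, by dominated convergence. They grow at most linearly. Hence global weak solutions exist, and our results apply to any of them.

\subsection{The regularized equation}
\label{sec:2.3}

For a field $m=m(x,t)$ of positive definite matrices we write
\[
Q[m]h(x,v,t)=\int\!\rmd\xi\,\varphi(x-\xi)\,\big(Q_{m(\xi,t)}h\big)(x,v,t)\,.
\]
With $m_g^\varphi=\varphi*m_g$, the regularized equation is
\begin{equation}
\label{reg}
\partial_tg+v\cdot\nabla_xg=Q[m_g^\varphi]g\,,\qquad g(0)=f_0\,.
\end{equation}
For $\eps=0$ it is Eq.~\eqref{kin}. We denote by $\varrho_g^\varphi,u_g^\varphi,T_g^\varphi,e_g^\varphi$ the fields of $m_g^\varphi$. For the operator \eqref{QFP} with $\lambda=1$, the right-hand side is
\[
D_g\Delta_vg+\nabla_v\cdot\big((v-U_g)g\big)\,,\qquad U_g=\varphi*u_g^\varphi\,,\quad D_g=\varphi*T_g^\varphi\,.
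\]

\begin{proposition}
\label{prop:reg}
Let $Q$ be given by Eq.~\eqref{QFP} with $\lambda=1$, and assume Eq.~\eqref{f0} and {\rm (P)}. For $\eps\in[0,1]$, Eq.~\eqref{reg} has a unique global classical solution. For each $\bar t>0$ there are $\kappa,C>0$, independent of $\eps$, such that for $0<t\le\bar t$,
\begin{gather}
\label{greg1}
m_g(x,t)\in\mc K_\kappa\,,\qquad \mc N_q(g(t))+\mc N_{q-2}(|\nabla_xg(t)|)\le C\,,\\
\label{greg2}
\mc N_{q-2}\big(|\nabla_vg(t)|+|\nabla_v^2g(t)|\big)\le Ct^{-1/2}\,.
\end{gather}
\end{proposition}

\subsection{Kinetic limit}
\label{sec:2.4}

In the setting of Proposition \ref{prop:reg}, let $f$ solve Eq.~\eqref{kin}. Let $\bar z_i=(\bar x_i,\bar v_i)$ be the strong solution of
\begin{equation}
\label{lim}
\rmd\bar x_i=\bar v_i\,\rmd t\,,\quad \rmd\bar v_i=\big(u_f(\bar x_i,t)-\bar v_i\big)\rmd t+\sqrt{2T_f(\bar x_i,t)}\,\rmd W_i\,,\quad\bar z_i(0)=z_i(0)\,.
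\end{equation}
When we compare trajectories, positions are lifted to $\bb R^d$ from a common initial point.

\begin{theorem}
\label{teo:main}
Let $Q$ be given by Eq.~\eqref{QFP} with $\lambda=1$, and assume Eq.~\eqref{f0} and {\rm (P)} with $q>d+16$. Then $\bar z_i(t)$ has density $f(t)$, so that the $\bar z_i$ are independent solutions of Eq.~\eqref{MKV}. For each $\bar t>0$ there is $C$ such that, for all $N\ge1$ and $\eps\in(0,1]$,
\begin{equation}
\label{rate}
\frac1N\sum_{i=1}^N\bb E\sup_{t\le\bar t}|z_i(t)-\bar z_i(t)|^2\le C\Big(\eps^2+\eps^{-4d-8}N^{-\frac1{4d+4}}\Big)\,.
\end{equation}
\end{theorem}

The right-hand side is at most $2C\eps^2$ when $\eps\ge N^{-\gamma}$, with $1/\gamma=(4d+4)(4d+10)$. We have not tried to optimize $\gamma$. In this range, the $j$-particle marginal $f_j^N(t)$ of the symmetrized law of the system satisfies $\mc W_2(f_j^N(t),f(t)^{\otimes j})^2\le 2Cj\eps^2$, as one sees by relabeling the pairs $(z_i,\bar z_i)$ at random.

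\section{Reformulation of the problem}
\label{sec:3}

We fix $\bar t>0$. The letter $C$ stands for constants that may depend on $d$, $\bar t$, $f_0$, $\lambda$, $\bar\varphi$, and $\kappa$, but never on $\eps$ or $N$.

\subsection{Backward characteristics}
\label{sec:3.1}

Let $m\colon\bb T^d\times[0,\bar t]\to\mc K_\kappa$ be continuous, and let $A,b,c$ be the coefficients of $Q[m]$. They are continuous and satisfy
\begin{equation}
\label{growth}
C^{-1}I\le A\le C\jb v^2I\,,\qquad|b|\le C\jb v\,,\qquad0\le c\le C\,.
\end{equation}
Given $(x,v,t)$, take a weak solution on $[0,t]$ of
\[
\rmd X_s=-V_s\,\rmd s\,,\qquad\rmd V_s=b\,\rmd s+\sqrt{2A}\,\rmd W_s\,,\qquad(X_0,V_0)=(x,v)\,,
\]
with coefficients evaluated at $(X_s,V_s,t-s)$, and let $\Gamma_s=\exp\int_0^sc$ along this path. Suppose that $h$ is a bounded classical solution of
\begin{equation}
\label{lin}
\partial_th+v\cdot\nabla_xh=Q[m]h+F\,,\qquad|F|\le Ct^{-1/2}\,.
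\end{equation}
Then
\begin{equation}
\label{FK}
h(x,v,t)=\bb E\Big[\Gamma_t\,h(X_t,V_t,0)+\int_0^t\!\rmd s\,\Gamma_s\,F(X_s,V_s,t-s)\Big]\,.
\end{equation}
Indeed, mollification in $(x,t)$ commutes with $\partial_t+v\cdot\nabla_x$ and $\nabla_v$. So It\^o's formula extends to $h$ on compact subsets of $\{t>0\}$, and the localization is removed by dominated convergence.

By Eq.~\eqref{growth} and It\^o's formula, for each $k\in\bb R$,
\begin{equation}
\label{mom}
\bb E\jb{V_s}^k\le C_k\jb v^k\,,\qquad\bb E\big(|X_s-x|^2+|V_s-v|^2\big)\le Cs\jb v^2\,.
\end{equation}
Therefore,
\begin{equation}
\label{maxp}
\mc N_k(h(t))\le C_k\,\mc N_k(h(0))+C_k\int_0^t\!\rmd s\,\mc N_k(F(s))\,.
\end{equation}

\subsection{Coupling with an independent process}
\label{sec:3.2}

Whenever the particle system is involved, the hypotheses are those of Theorem \ref{teo:main}, and we use Proposition \ref{prop:reg}. The proof of the latter relies only on Section \ref{sec:3.1} and on the first three results of Section \ref{sec:4}.

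By Eq.~\eqref{greg1}, $D_g\ge C^{-1}$, and $U_g$, $\sqrt{D_g}$ are bounded and Lipschitz in $x$, uniformly in $\eps$. Their derivatives of order $k\ge1$ are $O(\eps^{1-k})$. Let $\sigma_i=(y_i,w_i)$ solve
\begin{equation}
\label{aux}
\rmd y_i=w_i\,\rmd t\,,\quad\rmd w_i=\big(U_g(y_i,t)-w_i\big)\rmd t+\sqrt{2D_g(y_i,t)}\,\rmd W_i\,,\quad\sigma_i(0)=z_i(0)\,.
\end{equation}
These processes are independent. We denote their empirical measure by $\nu_N$.

For a smooth test function $G$, the function $\psi(x,v,s)=\bb E[G(\sigma_1(t))\,|\,\sigma_1(s)=(x,v)]$ is smooth in $(x,v)$ and solves the backward Kolmogorov equation of Eq.~\eqref{aux}, see \cite{K}. This is the adjoint of the linear equation satisfied by $g$, so $\int\!\rmd x\,\rmd v\,\psi g$ does not depend on $s$. Hence $\sigma_i(t)$ has density $g(t)$.

\subsection{The distance between the processes}
\label{sec:3.3}

We set
\[
\eta=\eps^{2d+4}\,,\qquad\vartheta=\eta^{-2}N^{-\frac1{2d+2}}\,,\qquad\tau=\inf\Big\{t\colon\frac1N\sum_i|z_i(t)-\sigma_i(t)|^2\ge\eta^2\Big\}\,,
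\]
and
\[
I_N(t)=\frac1N\sum_i\bb E\sup_{s\le t\wedge\tau}|z_i(s)-\sigma_i(s)|^2\,.
\]
Subtract Eq.~\eqref{aux} from Eq.~\eqref{part}. The Lipschitz bounds on $U_g$ and $\sqrt{D_g}$, together with the inequalities of Doob and Gr\"onwall, give
\begin{equation}
\label{IN}
I_N(\bar t)\le C\int_0^{\bar t}\!\rmd s\,\bb E\big[\id_{s<\tau}\mc D(s)\big]\,,
\end{equation}
where
\[
\mc D=\frac1N\sum_i\Big[|U_N-U_g|^2+d\big(\sqrt{D_N}-\sqrt{D_g}\big)^2\Big](x_i)\,.
\]
The bracket equals $\mc W_2(M_{U_N,D_N},M_{U_g,D_g})^2$, as in \cite{BP}.

Bounding $\mc D$ directly by the distance between the particles costs a negative power of $\eps$, which Gr\"onwall's inequality would exponentiate. We bound it instead by
\[
\delta_N(t)=\|m_N^\varphi(t)-m_g^\varphi(t)\|_{L^2(\bb T^d)}\,,
\]
for which we shall obtain a closed inequality. Fix $t\le\bar t$, and let $\psi^\xi$ be the matrix-valued function $\psi$ associated with $G(x,v)=\varphi(\xi-x)\,(1,v)\otimes(1,v)$. It\^o's formula gives
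\begin{equation}
\label{dual}
(m_N^\varphi-m_g^\varphi)(\xi,t)=\mc F^\xi+\int_0^t\!\rmd s\int\!\rmd\mu_N(s)\,\mc R^\xi(s)\,,
\end{equation}
where
\begin{align*}
\mc R^\xi&=(D_N-D_g)\Delta_v\psi^\xi+(U_N-U_g)\cdot\nabla_v\psi^\xi\,,\\
\mc F^\xi&=\int\!\rmd(\mu_N(0)-f_0)\,\psi^\xi(0)+\frac1N\sum_i\int_0^t\!\sqrt{2D_N(x_i)}\,\nabla_v\psi^\xi(z_i,s)\cdot\rmd W_i\,.
\end{align*}

\section{Preliminary estimates}
\label{sec:4}

The first lemma is the a priori estimate announced in the Introduction.

\begin{lemma}[Bounds on the fields]
\label{lem:tail}
Under the hypotheses of Theorem \ref{teo:wp}, let $g$ be a classical solution of Eq.~\eqref{reg} on $[0,\bar t]$, with $\eps\in[0,1]$. Suppose that
\[
\int_0^{\bar t}\!\rmd t\,\Lambda(t)\le L\,,\qquad\Lambda(t):=1+\|\lambda(\varrho_g^\varphi(t))\|_\infty\,.
\]
Then $m_g$ takes values in $\mc K_{2\kappa}$, with $\kappa>0$ depending only on $L$, $f_0$, $\lambda$, and $d$.
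\end{lemma}

\begin{proof}
In this proof the constants depend only on $L,f_0,\lambda,d$. Define
\[
\mc E(t)=\|\lambda(\varrho_g^\varphi)\,e_g^\varphi(t)\|_\infty\,,\qquad\Theta(t)=\rme+\int_0^t\!\rmd s\,\mc E(s)\,.
\]
The function $\mc E$ is continuous. For both operators, the coefficients of $Q[m_g^\varphi]$ satisfy
\begin{equation}
\label{struct}
\tr A+|v\cdot b|\le C(\Lambda|v|^2+\mc E)\,,\qquad v\cdot Av\le\mc E|v|^2\,,\qquad0\le c\le C\Lambda\,.
\end{equation}
For the operator \eqref{QL}, the second bound follows from the identity
\[
v\cdot\Pi\big((v-u)\otimes(v-u)\big)v=|u|^2|v|^2-(u\cdot v)^2\,.
\]

Fix $(x,v,t)$, write $\Theta=\Theta(t)$, and let $Y_s=(\Theta+|V_s|^2)^{1/2}$ along the backward characteristic. By It\^o's formula and Eq.~\eqref{struct}, $\rmd Y_s=a_s\rmd s+\rmd\beta_s$, where
\[
|a_s|\le C\Lambda(t-s)Y_s+C\mc E(t-s)\Theta^{-1/2}
\]
and $\beta$ is a martingale, starting from zero, with quadratic variation at most $2\Theta$. Hence $\beta^*=\sup_{s\le t}|\beta_s|$ satisfies
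\begin{equation}
\label{bern}
\bb P(\beta^*\ge r)\le2\rme^{-r^2/(4\Theta)}\,.
\end{equation}
Gr\"onwall's inequality, applied pathwise forward from $0$ and backward from $t$, gives
\begin{equation}
\label{two}
|V_t|\le C_1\big(|v|+\sqrt\Theta+\beta^*\big)\,,\qquad|v|\le C_1\big(|V_t|+\sqrt\Theta+\beta^*\big)\,.
\end{equation}

By Eq.~\eqref{FK}, $g(x,v,t)=\bb E[\Gamma_tf_0(X_t,V_t)]$ with $1\le\Gamma_t\le C$. Since $\bb P(\beta^*\le3\sqrt\Theta)\ge1/2$, the first inequality in Eq.~\eqref{two} yields
\begin{equation}
\label{low}
g(x,v,t)\ge\frac12\min\big\{f_0(y,w)\colon y\in\bb T^d,\ |w|\le5C_1\sqrt\Theta\big\}\quad\text{for }|v|\le\sqrt\Theta\,.
\end{equation}
If $|v|\ge3C_1\sqrt\Theta$, the second inequality forces $|V_t|\ge|v|/(3C_1)$ or $\beta^*\ge|v|/(3C_1)$. For smaller $|v|$ we use $g\le C$. With Eq.~\eqref{bern}, we obtain for all $v$
\begin{equation}
\label{up}
g(x,v,t)\le C\chi\jb v^{-q}+C\rme^{-|v|^2/(C\Theta)}\,,
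\end{equation}
where $\chi=1$ in case (P) and $\chi=0$ in case (G).

The bounds \eqref{low} and \eqref{up} do not depend on $x$, so they also hold for $\varphi*g$. Write $\varrho=\varrho_g^\varphi(x,t)$. The field $e_g^\varphi$ is the mean of $|v|^2$ under the probability density $\varphi*g/\varrho$. Splitting this mean at $|v|=R\ge\sqrt\Theta$, we get for some $C_2\ge1$
\[
e_g^\varphi\le R^2+\frac C\varrho\Big(\chi\,\Theta^{1+\frac{d-q}2}+\Theta^{1+\frac d2}\rme^{-R^2/(C_2\Theta)}\Big)\,.
\]
In case (P), Eq.~\eqref{low} gives
\begin{equation}
\label{rholow}
\varrho\ge C^{-1}\Theta^{\frac{d-q}2}\,.
\end{equation}
In both cases, the choice $R^2=C_2\Theta\big(\frac d2\log\Theta+\log_+\varrho^{-1}\big)$ therefore leads to
\[
e_g^\varphi\le C\Theta\big(\log\Theta+\log_+\varrho^{-1}\big)\,.
\]
Now $\lambda(\varrho)\log_+\varrho^{-1}\le C\Lambda\log\Theta$, by Eq.~\eqref{rholow} in case (P) and by assumption in case (G). Thus
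\[
\dot\Theta=\mc E\le C\Lambda\,\Theta\log\Theta\,,
\]
whence $\log\log\Theta\le CL$. Eqs.~\eqref{low} and \eqref{up} become $C^{-1}\id_{|v|\le1}\le g\le C\jb v^{-q}$, and the claim follows.
\end{proof}

We shall use two known interior estimates. Let $\mc C_r=\{(y,w,s)\colon|y|<r^3,\,|w|<r,\,-r^2<s\le0\}$. H\"older norms refer to the Euclidean distance.

\begin{proposition}
\label{prop:known}
Let $h$ be a bounded smooth solution in $\mc C_1$ of
\[
\partial_sh+w\cdot\nabla_yh=A:\nabla_w^2h+b\cdot\nabla_wh+ch+F\,,
\]
with smooth coefficients such that $K^{-1}I\le A\le KI$ and $|\nabla_wA|+|b|+|c|\le K$.

{\rm (1)} \cite{GIMV} There are $\alpha\in(0,\frac14]$ and $C$, depending only on $d$ and $K$, such that $\|h\|_{C^\alpha(\mc C_{1/2})}\le C(\|h\|_\infty+\|F\|_\infty)$.

{\rm (2)} \cite{DP,IM} The norms of $\nabla_wh$ and $\nabla_w^2h$ in $C^{\alpha/3}(\mc C_{1/2})$ are bounded by $C(\|h\|_\infty+\|F\|_{C^\alpha})$, where $C$ now also depends on the $C^\alpha(\mc C_1)$ norms of $A,b,c$.
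\end{proposition}

Part (1) is stated in \cite{GIMV} in divergence form. The bound on $\nabla_wA$ allows us to pass to that form, with $ch$ included in the source.

We denote by $[m]_\alpha$ the H\"older seminorm in $(x,t)\in\bb T^d\times[0,\bar t]$.

\begin{lemma}[The linear equation]
\label{lem:lin}
Assume Eq.~\eqref{f0}. Given $\kappa$ and $\bar t$, there are $\alpha,H,C>0$, independent of $\eps$, with the following property. If $m$ takes values in $\mc K_\kappa$ and $[m]_\alpha\le H$, then Eq.~\eqref{lin} with $F=0$ and $h(0)=f_0$ has a classical solution $h\ge0$ such that
\begin{gather}
\label{lin1}
\mc N_q(h(t))\le C\,,\qquad[m_h]_\alpha\le H\,,\\
\label{lin2}
\mc N_{q-2}\big(|\nabla_vh(t)|+|\nabla_v^2h(t)|\big)\le Ct^{-1/2}\,,\\
\label{lin3}
\mc N_{q-2}\big((Q_{m_1}-Q_{m_2})h(t)\big)\le Ct^{-1/2}|m_1-m_2|\qquad\forall\,m_1,m_2\in\mc K_\kappa\,.
\end{gather}
\end{lemma}

\begin{proof}
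\textit{Approximation.} Mollify $m$ and $f_0$. In $A$ and $b$, replace $v$ by a smooth compactly supported function which equals $v$ for $|v|\le n$ and has modulus at most $|v|$. Eqs.~\eqref{f0} and \eqref{growth} hold uniformly, $[m]_\alpha$ does not increase, and Eq.~\eqref{FK} defines a smooth solution $h\ge0$ \cite{K}. We prove pointwise estimates for this solution in $\{|v|\le n-1\}$, uniformly in the approximation. Together with Proposition \ref{prop:known}, they give a subsequence converging to a classical solution, which inherits them.

The bound $\mc N_q(h)\le C$ is Eq.~\eqref{maxp}. By Eq.~\eqref{f0},
\[
|f_0(x,v)-f_0(x',v')|\le C\big(|x-x'|+|v-v'|\big)\big(\jb v^{-q}+\jb{v'}^{-q}\big)\,.
\]
So Eqs.~\eqref{FK}, \eqref{mom}, and the Cauchy--Schwarz inequality give
\begin{equation}
\label{init}
|h(x,v,t)-f_0(x,v)|\le C\sqrt t\,\jb v^{1-q}\,.
\end{equation}

\smallskip\noindent
\textit{Rescaling.} Fix $(x_0,v_0,t_0)$ with $t_0>0$, and set $\ell=\jb{v_0}$, $r=\min\{\sqrt{t_0},\ell^{-1}\}$. Let $S=I$ for the operator \eqref{QFP}, and $S=(I+\Pi(v_0\otimes v_0))^{1/2}$ for the operator \eqref{QL}. Then $I\le S\le\ell I$.

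On $\mc K_\kappa\times\{|v-v_0|\le1\}$, the functions $S^{-1}A(m,v)S^{-1}$ and $\ell^{-1}b(m,v)$ are bounded and Lipschitz, and the first is bounded below by $C^{-1}I$, uniformly in $v_0$. This is clear for the operator \eqref{QFP}. For the operator \eqref{QL}, with $|a\wedge\zeta|^2=|a|^2|\zeta|^2-(a\cdot\zeta)^2$, it follows from
\begin{align*}
\zeta\cdot A\zeta&=\lambda(\varrho)\big(|v_0\wedge\zeta+(v-v_0-u)\wedge\zeta|^2+\zeta\cdot\Pi(\Sigma)\zeta\big)\,,\\
|S\zeta|^2&=|v_0\wedge\zeta|^2+|\zeta|^2\,,
\end{align*}
since $|v-v_0-u|\le C$ and $\Pi(\Sigma)\ge C^{-1}I$.

Define on $\mc C_1$
\[
\tilde h(y,w,s)=h\big(x_0+r^2sv_0+r^3Sy,\;v_0+rSw,\;t_0+r^2s\big)-f_0(x_0,v_0)\,.
\]
It solves the equation of Proposition \ref{prop:known}, with coefficients $S^{-1}AS^{-1}$, $rS^{-1}b$, $r^2c$, and source $r^2cf_0(x_0,v_0)$. Since $r\ell\le1$, the change of variables has a bounded Lipschitz constant. Hence the hypotheses of that proposition hold with $K$ independent of the regularity of $m$, and the $C^\alpha$ norms of the coefficients are at most $C(1+[m]_\alpha)$. Moreover,
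\begin{equation}
\label{osc}
\|\tilde h\|_\infty\le Cr\ell^{1-q}\,.
\end{equation}
This follows from $\mc N_q(h)\le C$ if $r=\ell^{-1}$, and from Eqs.~\eqref{init} and \eqref{f0} if $r=\sqrt{t_0}$. The source obeys the same bound.

\smallskip\noindent
\textit{H\"older bound.} Take $\alpha$ from Proposition \ref{prop:known}. Let $t\le t_0$ and $\delta=|x-x_0|+|t-t_0|$. The point $(x,v_0,t)$ has rescaled coordinates $w=0$ and $|y|+|s|\le3\delta r^{-4}$. If $\delta\le r^4/32$, it lies in $\mc C_{1/2}$, and
\[
|h(x,v_0,t)-h(x_0,v_0,t_0)|\le Cr\ell^{1-q}(\delta r^{-4})^\alpha\le C\ell^{1-q}\delta^\alpha\,.
\]
Otherwise $r\le C\delta^{1/4}$. The argument for Eq.~\eqref{osc} bounds the left-hand side by $C(r+\delta)\ell^{1-q}$, and the same estimate follows. After passing to the limit in the approximation and integrating in $v_0$, we get $[m_h]_\alpha\le H$, with $H$ independent of the regularity of $m$. This fixes $H$.

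\smallskip\noindent
\textit{Derivatives.} If $[m]_\alpha\le H$, Proposition \ref{prop:known}(2) and Eq.~\eqref{osc} give, at $(x_0,v_0,t_0)$,
\[
|\nabla_vh|\le C\ell^{1-q}\,,\qquad|S(\nabla_v^2h)S|\le Cr^{-1}\ell^{1-q}\le Ct_0^{-1/2}\ell^{2-q}\,.
\]
This proves Eq.~\eqref{lin2}. Eq.~\eqref{lin3} follows from $A:\nabla_v^2h=(S^{-1}AS^{-1}):(S(\nabla_v^2h)S)$ and the Lipschitz bounds on $S^{-1}AS^{-1}$, $\ell^{-1}b$, and $c$.
\end{proof}

We turn to the particle system. The next lemma is \cite[Lemma 4.3]{BP} with the constant $\max\varphi$ replaced by one. The symmetry behind this improvement is also used in \cite{S}. We write $\mc M_p=\frac1N\sum_i\jb{v_i}^p$.

\begin{lemma}[The weights]
\label{lem:weights}
For every configuration and every $p\ge2$,
\begin{equation}
\label{jensen}
\frac1N\sum_i\big(|U_N(x_i)|^2+dD_N(x_i)\big)^{p/2}\le\mc M_p\,.
\end{equation}
Moreover,
\begin{equation}
\label{m16}
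\frac1N\sum_i\bb E\sup_{t\le\bar t}\big(|v_i(t)|^{16}+|w_i(t)|^{16}\big)\le C\,.
\end{equation}
\end{lemma}

\begin{proof}
The matrix $P_{ij}=\int\!\rmd\xi\,\varphi(\xi-x_i)p_j(\xi)$ is nonnegative and symmetric, and its rows sum to one. Hence so do its columns. By Jensen's inequality,
\[
\big(|U_N(x_i)|^2+dD_N(x_i)\big)^{p/2}\le\Big(\sum_jP_{ij}|v_j|^2\Big)^{p/2}\le\sum_jP_{ij}|v_j|^p\,,
\]
and summing over $i$ gives Eq.~\eqref{jensen}. Since $q>d+16$, $f_0$ has a finite moment of order $16$. For the $v_i$, Eq.~\eqref{m16} follows from Eq.~\eqref{jensen} and the inequalities of Burkholder--Davis--Gundy and Gr\"onwall. For the $w_i$ we use that $U_g$ and $D_g$ are bounded.
\end{proof}

\begin{lemma}[The good set]
\label{lem:good}
For $s\le\bar t$ let $\mc G_s=\{\mc W_2(\nu_N(s),g(s))\le\eta\}$. Then
\begin{equation}
\label{bad}
\bb E\big[\id_{\mc G_s^\complement}\,\mc M_4(s)^2\big]\le C\eta\vartheta\,.
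\end{equation}
There is $\eps_0>0$ such that, for $\eps\le\eps_0$, the following holds on $\mc G_s\cap\{s<\tau\}$:
\begin{gather}
\label{good1}
\Big|\int\!\rmd(\mu_N(s)-g(s))\,G\Big|\le C\eta\quad\text{for all $G$ with }|G|+|\nabla_{x,v}G|\le\jb v^2\,,\\
\label{good2}
\varrho_N^\varphi\le C\,,\qquad|u_N^\varphi-u_g^\varphi|+|T_N^\varphi-T_g^\varphi|\le C|m_N^\varphi-m_g^\varphi|\quad\text{on }\bb T^d\,.
\end{gather}
\end{lemma}

\begin{proof}
For $N$ independent samples of a law on $\bb R^{2d}$, $d\ge2$, with a bounded moment of order $16$, the mean square $\mc W_2$ distance between the empirical measure and the law is at most $CN^{-1/d}\log(1+N)$ \cite[Theorem 1]{FG}. Therefore $\bb P(\mc G_s^\complement)\le C\eta^{-2}N^{-1/(d+1)}=C(\eta\vartheta)^2$. Since $\mc M_4^4\le\mc M_{16}$, Eq.~\eqref{bad} follows from Eq.~\eqref{m16} and the Cauchy--Schwarz inequality.

On $\mc G_s\cap\{s<\tau\}$ we have $\mc W_2(\mu_N(s),g(s))\le2\eta$. For $z=(x,v)$ and $z'=(x',v')$, by separating the cases $|v-v'|\le1$ and $|v-v'|>1$, we find
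\[
|G(z)-G(z')|\le C\big(\jb{v'}^2|z-z'|+|z-z'|^2\big)\,.
\]
Integrating against an optimal coupling, with $z'$ distributed according to $g(s)$, gives Eq.~\eqref{good1}. In particular $\|m_N^\varphi-m_g^\varphi\|_\infty\le C\eps^{-d-1}\eta$. For small $\eps$ both matrices thus belong to $\mc K_{\kappa/2}$, which implies Eq.~\eqref{good2}.
\end{proof}

\begin{lemma}
\label{lem:psi}
For $0\le s\le t\le\bar t$ and $0\le j\le3$,
\begin{equation}
\label{psi1}
|\nabla_{x,v}^j\psi^\xi(x,v,s)|\le C\eps^{-d-j}\jb v^2\,.
\end{equation}
The kernel $k(\xi,x)=\int\!\rmd v\,|\psi^\xi(x,v,s)|\jb v^{2-q}$ defines an operator on $L^2(\bb T^d)$ of norm at most $C$.
\end{lemma}

\begin{proof}
The derivatives of the flow of Eq.~\eqref{aux} solve linear equations \cite{K}, whose homogeneous part involves only the first derivatives of the coefficients. These are bounded uniformly in $\eps$. By induction, the derivatives of the flow of order $j\ge1$ are $O(\eps^{1-j})$ in every $L^p(\bb P)$, $p<\infty$. The chain rule gives Eq.~\eqref{psi1}.

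Next, $|\psi^\xi|\le\psi_+^\xi$, where $\psi_+^\xi$ is associated with $G=\varphi(\xi-x)\jb v^2$. Since $\int\!\rmd\xi\,\psi_+^\xi\le C\jb v^2$, we have $\int\!\rmd\xi\,k(\xi,x)\le C$. On the other hand, with $\omega=\jb v^{2-q}$,
\[
-\frac{\rmd}{\rmd s}\int\!\rmd x\,\rmd v\,\psi_+^\xi\,\omega=\int\!\rmd x\,\rmd v\,\psi_+^\xi\,Q[m_g^\varphi]\omega\le C\int\!\rmd x\,\rmd v\,\psi_+^\xi\,\omega\,.
\]
At $s=t$ the last integral equals $\int\!\rmd v\,\jb v^{4-q}$. Thus $\int\!\rmd x\,k(\xi,x)\le C$, and Schur's test concludes the proof.
\end{proof}

\section{Proofs}
\label{sec:5}

\subsection{Proof of Theorem \ref{teo:wp} and Proposition \ref{prop:reg}}
\label{sec:5.1}

We treat Eq.~\eqref{reg} for all $\eps\in[0,1]$ at once. Let $\pi_\kappa$ be the nearest-point projection onto $\mc K_\kappa$, which is $1$-Lipschitz. We first solve the truncated equation
\begin{equation}
\label{trunc}
\partial_tg+v\cdot\nabla_xg=Q[\pi_\kappa(m_g^\varphi)]g\,,\qquad g(0)=f_0\,.
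\end{equation}

Let $\mc X$ be the set of fields $m\colon\bb T^d\times[0,\bar t]\to\mc K_\kappa$ with $[m]_\alpha\le H$. It is complete in the uniform norm. For $m\in\mc X$, let $h$ be given by Lemma \ref{lem:lin} and set $\Psi(m)=\pi_\kappa(\varphi*m_h)$. By Eq.~\eqref{lin1}, $\Psi$ maps $\mc X$ into itself.

Let $h'$ be any bounded classical solution of the homogeneous linear equation for a continuous field $m'$ with values in $\mc K_\kappa$. Then $h-h'$ solves Eq.~\eqref{lin} for the field $m'$, with $F=(Q[m]-Q[m'])h$. By Eqs.~\eqref{maxp} and \eqref{lin3},
\begin{equation}
\label{stab}
\mc N_{q-2}\big(h(t)-h'(t)\big)\le C\mc N_{q-2}\big(f_0-h'(0)\big)+C\int_0^t\!\frac{\rmd s}{\sqrt s}\,\|m(s)-m'(s)\|_\infty\,.
\end{equation}
Since $q-2>d+2$, the left-hand side controls $\|m_h(t)-m_{h'}(t)\|_\infty$. Hence $\Psi$ is a contraction for the norm $\sup_t\rme^{-\theta\sqrt t}\|m(t)\|_\infty$ when $\theta$ is large. Its fixed point gives a solution $g_\kappa$ of Eq.~\eqref{trunc}.

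Eq.~\eqref{stab} and Gr\"onwall's inequality show that any other classical solution of Eq.~\eqref{trunc} equals $g_\kappa$. As $\bar t$ is arbitrary, $g_\kappa$ is global. The same argument, with $h'$ a spatial translate of $g_\kappa$, gives
\begin{equation}
\label{lip}
\mc N_{q-2}(|\nabla_xg_\kappa(t)|)\le C\qquad\forall\,t\le\bar t\,.
\end{equation}

We now remove the truncation. For $\kappa$ so small that $m_{f_0}$ takes values in $\mc K_{2\kappa}$, let
\[
t_\kappa=\sup\{t\colon m_{g_\kappa}(x,s)\in\mc K_\kappa\ \ \forall\,x\in\bb T^d,\ \forall\,s\le t\}\,.
\]
Since $\mc K_{2\kappa}$ lies in the interior of $\mc K_\kappa$, we have $t_\kappa>0$. By the convexity of $\mc K_\kappa$, $g_\kappa$ solves Eq.~\eqref{reg} up to time $t_\kappa$. Conversely, the moments of a classical solution of Eq.~\eqref{reg} on $[0,\bar t]$ lie in some $\mc K_{2\kappa}$, by compactness. That solution then equals $g_\kappa$, and $t_\kappa>\bar t$. So there is a unique maximal solution $g$, defined up to $t^*=\sup_\kappa t_\kappa$.

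Suppose that $t^*<\infty$ and $\int_0^{t^*}\!\rmd t\,\Lambda(t)<\infty$. Lemma \ref{lem:tail} provides a single $\kappa$ such that $m_g\in\mc K_{2\kappa}$ on $[0,t^*)$. Then $g=g_\kappa$ on this interval, and $t_\kappa>t^*$ by the continuity of $m_{g_\kappa}$. This contradiction proves Eq.~\eqref{crit}. The remaining claims of Theorem \ref{teo:wp} follow from $g=g_\kappa$ and Eq.~\eqref{lip}.

If $\lambda=1$, Lemma \ref{lem:tail} applies with $L=2\bar t$, so $\kappa$ does not depend on $\eps$. Proposition \ref{prop:reg} follows from Eqs.~\eqref{lin1}, \eqref{lin2}, and \eqref{lip}. \qed

\subsection{Upper bound on \texorpdfstring{$\delta_N$}{delta}}
\label{sec:5.2}

In the rest of this section $0<\eps\le\eps_0$. We show that
\begin{equation}
\label{delta}
a(t)^2:=\bb E\big[\id_{t<\tau}\,\delta_N(t)^2\big]\le C\vartheta\qquad\forall\,t\le\bar t\,,
\end{equation}
by estimating the terms of Eq.~\eqref{dual}.

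\smallskip\noindent
\textit{The fluctuation.} By the independence of the initial data, It\^o's isometry, Eq.~\eqref{psi1}, and Lemma \ref{lem:weights},
\begin{equation}
\label{e1}
\bb E|\mc F^\xi|^2\le\frac{C\eps^{-2d-2}}N\Big(1+\int_0^t\!\rmd s\,\frac1N\sum_i\bb E\big[D_N(x_i)\jb{v_i}^4\big]\Big)\le C\vartheta\,.
\end{equation}

\smallskip\noindent
\textit{The bad set.} Eqs.~\eqref{psi1} and \eqref{jensen} give $|\int\!\rmd\mu_N\,\mc R^\xi|\le C\eps^{-d-2}\mc M_4$ for every configuration. By Eq.~\eqref{bad},
\begin{equation}
\label{e2}
\bb E\Big[\id_{\mc G_s^\complement}\Big|\int\!\rmd\mu_N(s)\,\mc R^\xi(s)\Big|^2\Big]\le C\eps^{-2d-4}\eta\vartheta=C\vartheta\,.
\end{equation}

\smallskip\noindent
\textit{The good set.} On $\mc G_s\cap\{s<\tau\}$, Eq.~\eqref{good2} shows that $U_N-U_g$ and $D_N-D_g$ have $L^2$ norm at most $C\delta_N(s)$, and $C^1$ norm at most $C\eps^{-d-1}\delta_N(s)$. With Eq.~\eqref{psi1} this yields
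\[
|\mc R^\xi|+|\nabla_{x,v}\mc R^\xi|\le C\eps^{-2d-4}\delta_N(s)\jb v^2\,.
\]
By Eq.~\eqref{good1} and the choice of $\eta$,
\begin{equation}
\label{e3}
\Big|\int\!\rmd(\mu_N(s)-g(s))\,\mc R^\xi(s)\Big|\le C\delta_N(s)\,.
\end{equation}
In the remaining term the fields do not depend on $v$, so we can move the derivatives from $\psi^\xi$ to $g$:
\[
\int\!\rmd x\,\rmd v\,g\,\mc R^\xi=\int\!\rmd x\,\rmd v\,\psi^\xi\big[(D_N-D_g)\Delta_vg-(U_N-U_g)\cdot\nabla_vg\big]\,.
\]
By Eq.~\eqref{greg2} and the second part of Lemma \ref{lem:psi},
\begin{equation}
\label{e4}
\Big\|\int\!\rmd x\,\rmd v\,g(s)\,\mc R^\xi(s)\Big\|_{L^2(\rmd\xi)}\le Cs^{-1/2}\delta_N(s)\,.
\end{equation}

Multiply Eq.~\eqref{dual} by $\id_{t<\tau}$ and take the norm in $L^2(\bb P\otimes\rmd\xi)$. Since $\id_{t<\tau}\le\id_{s<\tau}$ for $s\le t$, Minkowski's inequality and Eqs.~\eqref{e1}--\eqref{e4} give
\[
a(t)\le C\sqrt\vartheta+C\int_0^t\!\frac{\rmd s}{\sqrt s}\,a(s)\,.
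\]
The function $a$ is bounded because of Eq.~\eqref{m16}, so Gr\"onwall's inequality proves Eq.~\eqref{delta}.

\subsection{Upper bound on \texorpdfstring{$I_N$}{IN}}
\label{sec:5.3}

On $\mc G_s\cap\{s<\tau\}$ we use $D_g\ge C^{-1}$, Jensen's inequality, and Eq.~\eqref{good2} to obtain
\[
\mc D(s)\le\frac CN\sum_i\big(\varphi*|m_N^\varphi-m_g^\varphi|^2\big)(x_i)=C\int\!\rmd\xi\,\varrho_N^\varphi\,|m_N^\varphi-m_g^\varphi|^2\le C\delta_N(s)^2\,.
\]
On $\mc G_s^\complement$ we use $\mc D\le C\mc M_2\le C\mc M_4^2$, which follows from Eq.~\eqref{jensen}. Eqs.~\eqref{IN}, \eqref{delta}, and \eqref{bad} then give
\[
I_N(\bar t)\le C\vartheta\,,\qquad\bb P(\tau\le\bar t)\le\eta^{-2}I_N(\bar t)\le C\eta^{-2}\vartheta\,.
\]
On the event $\{\tau\le\bar t\}$ we apply the Cauchy--Schwarz inequality and Eq.~\eqref{m16}. We conclude that
\begin{equation}
\label{near}
\frac1N\sum_i\bb E\sup_{t\le\bar t}|z_i(t)-\sigma_i(t)|^2\le C\vartheta+C\eta^{-1}\sqrt\vartheta\le C\eps^{-4d-8}N^{-\frac1{4d+4}}\,.
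\end{equation}

\section{Removing the cutoff and conclusion}
\label{sec:6}

\begin{proof}[Proof of Theorem \ref{teo:main}]
Let $f$ and $g$ solve Eqs.~\eqref{kin} and \eqref{reg}. The difference $f-g$ solves Eq.~\eqref{lin} for the field $m_g^\varphi$, with zero datum and source
\[
F=\int\!\rmd\xi\,\varphi(x-\xi)\big(Q_{m_f(x,t)}-Q_{m_g^\varphi(\xi,t)}\big)f\,.
\]
Since $m_f$ is Lipschitz in $x$, for $|x-\xi|\le\eps$ we have
\begin{equation}
\label{mm}
|m_f(x,t)-m_g^\varphi(\xi,t)|\le C\eps+C\mc N_{q-2}\big(f(t)-g(t)\big)\,.
\end{equation}
By construction $f$ satisfies Eq.~\eqref{lin3}. So Eq.~\eqref{maxp} and Gr\"onwall's inequality give
\begin{equation}
\label{fg}
\mc N_{q-2}\big(f(t)-g(t)\big)\le C\eps\qquad\forall\,t\le\bar t\,.
\end{equation}
By Eqs.~\eqref{mm} and \eqref{fg}, $|U_g-u_f|+|\sqrt{D_g}-\sqrt{T_f}|\le C\eps$. The processes \eqref{lim} and \eqref{aux} have uniformly Lipschitz coefficients, the same data, and the same noise. Therefore
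\begin{equation}
\label{last}
\bb E\sup_{t\le\bar t}|\sigma_i(t)-\bar z_i(t)|^2\le C\eps^2\,.
\end{equation}

Since $\sigma_i(t)$ has density $g(t)$, letting $\eps\to0$ in Eqs.~\eqref{fg} and \eqref{last} shows that $\bar z_i(t)$ has density $f(t)$. Hence $u_f$ and $T_f$ are the conditional moments in Eq.~\eqref{MKV}. For $\eps\le\eps_0$, Eq.~\eqref{rate} follows from Eqs.~\eqref{near} and \eqref{last}. For $\eps>\eps_0$ it follows from Eqs.~\eqref{m16} and \eqref{last} by increasing $C$.
\end{proof}

\end{document}
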